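\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\bP{\mathbf P}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\fa{\mathfrak a}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fz{\mathfrak z}
\newcommand\bs{\backslash}
\newcommand\norm[1]{\lVert #1\rVert}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Prob{Prob}

\begin{document}

\title[Quantum unique ergodicity: one bounded factor]{Quantum unique ergodicity without Hecke operators: the case of one bounded factor}
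\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a semisimple Lie group $G'\times S$, with $S$ simple. We prove quantum unique ergodicity for all sequences of joint eigenfunctions on the associated locally symmetric space whose spectral parameters in the factor $S$ are bounded and asymptotically tempered. No Hecke operators are used. The factors may have any type and rank, and the parameters in $G'$ may degenerate in any way. For non-uniform lattices the result holds up to escape of mass. The main tool is a measure rigidity theorem which has no entropy hypothesis and requires invariance under a single element of $G'$.
\end{abstract}
\maketitle

\section{Introduction}

Silberman \cite{Sil} showed that every quantum limit on a locally symmetric space lifts to a measure invariant under a non-trivial diagonalizable group $A_1$. When the spectral parameters are degenerate, $A_1$ may be a singular one-parameter group, and he pointed out that the classification theorems for invariant measures then do not apply. This paper determines the lift when the degeneracy comes from a simple factor in which the parameters remain bounded. The main ingredient is a drift argument for a reversible random walk along that factor.

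\subsection{Quantum limits; the main result}

Let $G=G'\times S$ be a connected semisimple Lie group with finite center and no compact factors, where $S$ is simple and $G'$ is non-trivial. Let $K_G$ be a maximal compact subgroup and $\Gamma<G$ an irreducible lattice. Give $X=\Gamma\bs G$ and $Y=X/K_G$ their natural probability measures $dx$ and $dy$.

Let $\psi_n\in L^2(Y)$ be normalized joint eigenfunctions of the invariant differential operators. Write their spectral parameters as $\nu_n=(\nu_n',\nu_n^S)$, normalized so that tempered parameters are purely imaginary, and assume $\norm{\nu_n}\to\infty$. Sarnak's conjecture (see \cite[\S1.3]{Sil}), which extends that of Rudnick and Sarnak \cite{RS} to higher rank, asserts that the measures
\[
\bar\mu_n=|\psi_n|^2\,dy
\]
converge weak-* to $dy$. The conjecture makes no reference to Hecke operators, and we prove the following case of it.

\begin{thm}\label{thm:main}
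Suppose that $\nu_n^S$ is bounded and $\Re(\nu_n^S)\to0$. Then every weak-* limit of the $\bar\mu_n$ is a constant multiple of $dy$. In particular, if $Y$ is compact then $\bar\mu_n\to dy$.
\end{thm}

The theorem applies, for example, to all irreducible quotients of $\mathbb H^d\times\mathbb H^d$, of a product of complex balls, or of $(\mathrm{SL}_d(\R)/\mathrm{SO}(d))^2$. It concerns every vector of every joint eigenspace in the stated range, whatever the multiplicity. The lattice need not be a congruence lattice.

\subsection{Outline of the proof}

We first isolate the property of the lift that forces it to be uniform.

\begin{defn}
Let $\mu$ be an $S$-quasi-invariant measure on $X$. A \emph{projective factor} of $\mu$ is a Borel map $\beta\colon X'\to\Prob(\PP(V))$ such that $\beta(xs)=s^{-1}\beta(x)$ and no value of $\beta$ is $S$-invariant. Here $X'$ is an $S$-invariant Borel set of positive measure and $V$ is a finite-dimensional real representation of $\Ad(S)$.
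\end{defn}

\begin{thm}\label{thm:rigid}
Let $a\in G'$ satisfy $a^m\to\infty$ as $m\to\infty$. Let $\mu$ be a probability measure on $X$ which is $a$-invariant, is $S$-quasi-invariant, and has no projective factor. Then $\mu=dx$.
\end{thm}

This is proved in Section \ref{sec:rigid}. We take two nearby points on one $a$-orbit and move both by the same random walk on $S$, until their distance reaches a prescribed size. If both are then typical, their common ergodic component acquires extra invariance in the limit. The difficulty is to be typical at exactly that moment. We arrange this by following one trajectory into its past, resampling its future from there, and applying Doob's maximal inequality.

Section \ref{sec:limits} shows that the singular part of the lift has no projective factor. Such a factor would embed a spherical representation of $S$ in a representation induced from a parabolic or a reductive subgroup. In the parabolic case a commutator identity gives horospherical invariance. In the reductive case we find an open set of directions at infinity in which the eigenfunction decays too quickly to be tempered.

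\subsection{Earlier work and the measure rigidity problem}

The closest earlier result is that of Brooks and Lindenstrauss \cite[\S5]{BL}, building on \cite{Lin01,Lin06}. They treat compact irreducible quotients of $\mathbb H^2\times\mathbb H^2$, with no temperedness assumption. Their proof has the three steps usual in the arithmetic theory: a lift, an entropy bound, and a classification of measures of positive entropy.

For larger groups this scheme meets two obstacles. The first is that $A_1$ may be singular. The second is that the limit may charge orbits of large subgroups, which is hard to exclude even with all Hecke operators available. Shem-Tov and Silberman overcome it for Hecke eigenfunctions on products of hyperbolic $2$- and $3$-spaces \cite{SS1}; for the difficulty in dimension $4$ see \cite{SS2,dFS}. Without Hecke operators, Anantharaman and Silberman \cite{AS} obtain a Haar component of the limit on certain spaces of higher rank.

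In \cite[\S1.3]{Sil} Silberman asks whether an $A_1$-invariant limit of Hecke eigenfunctions must be a combination of algebraic measures. We answer the version of this question in which the convolution operators of $S$ take the place of the Hecke operators. Let $K<S$ be a maximal compact subgroup, and write $\hat\kappa$ for the spherical transform of $\kappa\in C_c(K\bs S/K)$.

\begin{thm}\label{thm:problem}
Let $\lambda$ be a tempered parameter for $S$. Let $u_n\in L^2(X)$ be a bounded sequence of $K$-invariant vectors with $\norm{\kappa u_n-\hat\kappa(\lambda)u_n}\to0$ for all $\kappa\in C_c(K\bs S/K)$. Suppose that $|u_n|^2dx$ converges weak-* to a measure $\sigma$ which is invariant under an element $a$ as in Theorem \ref{thm:rigid}. Then $\sigma$ is a multiple of $dx$.
\end{thm}

The proofs use several known ideas. Extra invariance from the divergence of nearby typical points goes back to Ratner. Sliding the base point along a trajectory is borrowed from the low entropy method \cite{Lin06,EL08}. Resampling the future, with time measured by expansion, comes from the exponential drift of Benoist--Quint \cite{BQ}, Eskin--Mirzakhani \cite{EM} and Eskin--Lindenstrauss \cite{EsL}. Section \ref{sub:growth} adapts arguments of Furstenberg \cite{Fur}. Section \ref{sub:red} is modelled on the work of Weich and Wolf \cite{WW} on quotients of infinite volume.

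Sarnak's conjecture as a whole is not settled here. We say nothing about simple groups, or about parameters that grow in every factor, and we do not exclude escape of mass. The following case is also left open; Section \ref{sub:example} shows where our argument stops.

\begin{problem}
Does Theorem \ref{thm:main} hold without the assumption $\Re(\nu_n^S)\to0$?
\end{problem}

\section{Notation and preliminaries}

\subsection{Structure theory}

Let $\fs=\fk\oplus\fp$ be the Cartan decomposition of the Lie algebra of $S$, with involution $\theta$ and Killing form $B$. We use the norm $\norm v^2=-B(v,\theta v)$. For $s\in S$ let $\norm s$ be the operator norm of $\Ad(s)$. Since $\Ad(s)$ preserves $B$, we have $\norm{s^{-1}}=\norm s$.

Fix a maximal abelian subspace $\fa\subset\fp$, with open positive chamber $\fa^+$, Weyl group $W$ and half-sum of positive roots $\rho$. For $0\ne Z\in\fa$ let $\fl_Z$ be the centralizer of $Z$, and let $\fu_Z$ be the sum of the positive eigenspaces of $\ad Z$. Put $\rho_Z=\frac12\operatorname{tr}(\ad Z|\fu_Z)$ and $U_Z=\exp\fu_Z$. The normalizer $Q_Z$ of $U_Z$ is a proper parabolic subgroup, and every proper parabolic subgroup is conjugate to one of these.

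The group $G$ acts on $X$ and on measures from the right, and on functions by $(gF)(x)=F(xg)$.

\begin{fact}[Irreducible lattices]\label{f:lattice}\leavevmode
\begin{enumerate}
\item The group $\Gamma\cap G'$ is finite, and $\Gamma$ projects densely to $G'$. Hence a finite $S$-invariant measure on $X$ is a multiple of $dx$.
\item (Howe--Moore) The action of $G$ on $(X,dx)$ is mixing.
\item A finite measure on $X$ invariant under $U_Z$ and $\exp(\R Z)$ is a multiple of $dx$. This follows from the equidistribution of expanding pieces of horospheres \cite[\S2.2]{KM}.
\end{enumerate}
\end{fact}

\subsection{Representation theory}

A vector $\psi$ in a unitary representation of $S$ is \emph{$\lambda$-spherical} if it is $K$-invariant and $\kappa\psi=\hat\kappa(\lambda)\psi$ for all $\kappa\in C_c(K\bs S/K)$. Such a vector is smooth. If non-zero, it generates the irreducible spherical representation $\pi_\lambda$.

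\begin{fact}[Spherical representations]\label{f:sph}
Let $\lambda\in i\fa^*$ and let $\psi$ be $\lambda$-spherical.
\begin{enumerate}
\item For $0\neq Z\in\fa$ put $q_Z(t)=\prod_{w\in W}\bigl(t-(w\lambda)(Z)\bigr)$. Then
\[
q_Z(Z+\rho_Z)\psi\in\fu_{-Z}\,U(\fs_{\mathbb C})\psi .
\]
This follows from the Harish-Chandra homomorphism relative to $\fl_Z$, because $Z$ is a root of $\prod_w(t-wZ)$, whose coefficients are $W$-invariant.
\item \cite{CHH} For smooth $v,v'\in\pi_\lambda$ and $T\in\overline{\fa^+}$ we have
\[
|\langle\exp(T)v,v'\rangle|\ll(1+\norm T)^de^{-\rho(T)}.
\]
Here $d$ depends only on $S$, and the constant is controlled by Sobolev norms of $v$ and $v'$.
\item (\cite{BS}; see the proof of \cite[Thm.\ 1.1]{WW}) Let $F$ be a joint eigenfunction on $S/K$ with parameter $\lambda$ and at most exponential growth. Suppose that $F$ is square integrable on $\Omega\exp(\mathcal C)K$, where $\Omega\subset K$ is a non-empty open set and $\mathcal C\subset\fa^+$ is a non-empty open cone. Then $F=0$.
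\end{enumerate}
\end{fact}

A \emph{covariant representation} of a closed subgroup $H\le S$ is a unitary representation $\tau$ of $H$ on a separable Hilbert space, together with a non-degenerate representation $E$ of $C_0(X)$ such that $\tau(h)E(F)\tau(h)^{-1}=E(hF)$. We also regard $E$ as a projection-valued measure. The \emph{mass} of a vector $\psi$ is the measure $\sigma_\psi(F)=\langle E(F)\psi,\psi\rangle$. Thus $\sigma_{h\psi}=\sigma_\psi h^{-1}$.

\begin{fact}[Imprimitivity; Mackey, Takesaki \cite{Tak}]\label{f:imp}
Let $(\cH,E)$ be a covariant representation of $S$. Suppose that $E$ is carried by an invariant Borel set admitting an equivariant Borel map to $H\bs S$. Then $(\cH,E)$ is induced from a covariant representation $(\cH_0,\tau,E_0)$ of $H$. That is, $\cH$ is the space of functions $f\colon S\to\cH_0$, square integrable modulo $H$, with
\[
f(hs)=\delta_H(h)^{1/2}\tau(h)f(s).
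\]
The group $S$ acts by right translation, and $(E(F)f)(s)=E_0(sF)f(s)$. Here $\delta_H$ is the modular character.
\end{fact}

\subsection{Ergodic theory}

\begin{fact}[Projective actions]\label{f:proj}\leavevmode
\begin{enumerate}
\item \cite[\S3.2]{Zim} The $S$-orbits in $\Prob(\PP(V))$ are locally closed, and their stabilizers in $\Ad(S)$ are algebraic. An $S$-invariant probability measure on $\PP(V)$ is carried by the fixed points. In particular there is none on $\PP(\fs)$.
\item (Borel--Tits, Mostow) A proper algebraic subgroup of $S$ either lies in a proper parabolic subgroup, or is reductive and conjugate to a $\theta$-stable subgroup.
\item (Guivarc'h, Royer, Virtser; see \cite{Gui,Led}) Let $(x_n)$ be a stationary Markov chain, and let $g_n\in\mathrm{SL}(V)$ be bounded matrices attached to its transitions $x_{n-1}\to x_n$. If the top Lyapunov exponent vanishes almost surely, then there is a measurable family $m_x\in\Prob(\PP(V))$ with $g_1m_{x_0}=m_{x_1}$ almost surely.
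\end{enumerate}
\end{fact}

We shall also use the following remark without comment. Suppose that $\beta(xs)=s^{-1}\beta(x)$ holds almost everywhere for each $s$ in a set of positive Haar measure. The elements $s$ with this property form a group, so they exhaust $S$. Then $\beta$ agrees almost everywhere with a map that is equivariant on an invariant conull set \cite[Prop.\ B.5]{Zim}.

\section{Rigidity without entropy}\label{sec:rigid}

Let $a$ and $\mu$ be as in Theorem \ref{thm:rigid}. Consider the points $x$ for which $\frac1N\sum_{m<N}\delta_{xa^m}$ converges to a probability measure $z(x)$. They form a conull Borel set invariant under $a$ and $S$, and
\[
z(xa)=z(x),\qquad z(xs)=z(x)s,\qquad \mu=\int z(x)\,d\mu(x).
\]
Every $a$-invariant measurable function is almost everywhere a function of $z(x)$.

The Lie algebra of the stabilizer of $z(x)$ in $S$ depends equivariantly on $x$. Since $\fs$ is simple and $\mu$ has no projective factor, it equals $0$ or $\fs$ almost everywhere. Where it equals $\fs$ we have $z(x)=dx$, by Fact \ref{f:lattice}(1). So if $\mu\ne dx$, we may restrict $\mu$ to an invariant set and assume that
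\begin{equation}\label{eq:discrete}
\text{the stabilizer of $z(x)$ in $S$ is discrete for almost every $x$.}
\end{equation}
We shall derive a contradiction.

\subsection{A reversible walk}

Let $\kappa$ be normalized Haar measure on a compact symmetric neighbourhood of $1$ in $S$. Let $\iota(x,s)=(xs,s^{-1})$, and set
\[
m=\tfrac12\bigl(\mu\otimes\kappa+\iota_*(\mu\otimes\kappa)\bigr).
\]
The projection of $m$ to $X$ is $a$-invariant and equivalent to $\mu$. We replace $\mu$ by this projection and write $dm=p(x,s)\,d\mu(x)\,d\kappa(s)$, where $p>0$. Since $m$ is $a$-invariant, the probability measure $dp_x(s)=p(x,s)\,d\kappa(s)$ depends only on $z(x)$.

The \emph{walk} is the Markov chain which moves from $x$ to $xs$, with $s$ drawn from $p_x$. We write its position as $x_n=x_0\ell_n$ with $\ell_n\in S$. Because $m$ is $\iota$-invariant, $\mu$ is stationary and the walk is reversible.

By the Markov--Kakutani theorem there is a measurable family $\eta_x\in\Prob(\PP(\fs))$, depending only on $z(x)$, such that almost everywhere
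\begin{equation}\label{eq:harm}
\eta_x=\int\Ad(s)\,\eta_{xs}\,dp_x(s).
\end{equation}

\begin{lem}\label{lem:proper}
For almost every $x$, the measure $\eta_x$ vanishes on all proper projective subspaces.
\end{lem}
\begin{proof}
Otherwise let $k<\dim\fs$ be the least integer such that, for $x$ in a set of positive measure, $\eta_x$ charges some $k$-dimensional subspace. For almost every $x$, distinct $k$-dimensional subspaces then meet in $\eta_x$-null sets. So the largest mass $M(x)$ of such a subspace is attained, and where $M(x)>0$ it is attained by a finite collection $\mathcal W_x$.

By \eqref{eq:harm} we have $M(x)\le\int M(xs)\,dp_x(s)$. Stationarity forces equality, and then $\int(M(xs)-M(x))^2\,dm=0$. Using \eqref{eq:harm} again, we obtain $\Ad(s^{-1})\mathcal W_x\subset\mathcal W_{xs}$ for $m$-almost every $(x,s)$ with $M(x)>0$. Applying $\iota$ gives the reverse inclusion. The uniform measure on $\mathcal W_x\subset\PP(\bigwedge^k\fs)$ is therefore a projective factor, which is a contradiction.
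\end{proof}

By Lusin's theorem and \eqref{eq:discrete} we can choose compact sets $\cK_j$, with $\mu(\cK_j)\to1$, such that:
\begin{itemize}
\item the maps $z$ and $\eta$ are continuous on $\cK_j$;
\item for $x\in\cK_j$ the conclusion of Lemma \ref{lem:proper} holds, and \eqref{eq:harm} holds along almost every path from $x$;
\item for $x\in\cK_j$, no element $\exp v$ with $v\in\fs$ and $0<\norm v\le1/j$ fixes $z(x)$.
\end{itemize}

\subsection{Growth of vectors}\label{sub:growth}

Given a constant $c_j>0$, call a path \emph{$j$-good} for a vector $v\in\fs$, or for the line through $v$, if
\[
\norm{\Ad(\ell_n^{-1})v}\ge c_j\norm{\ell_n}\norm v\quad\text{for all $n\ge0$ with $x_n\in\cK_j$.}
\]
The opposite inequality always holds with constant $1$.

\begin{lem}\label{lem:good}
One can choose $c_j$ so that, for all $x\in\cK_j$ and all $v\neq0$, the path from $x$ is $j$-good for $v$ with probability at least $1-1/j$.
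\end{lem}
\begin{proof}
Represent points of $\PP(\fs)$ by unit vectors. For a unit vector $v$ put $D(v,\varepsilon)=\{w:|B(w,v)|\le\varepsilon\}$. By Lemma \ref{lem:proper} and compactness,
\[
\omega(\varepsilon)=\sup_{x\in\cK_j,\ \norm v=1}\eta_x(D(v,\varepsilon))\longrightarrow0\qquad(\varepsilon\to0).
\]
Fix $\varepsilon$ with $\omega(\varepsilon)\le\frac12$. For every $\ell\in S$ there is a unit vector $v'$ such that $\norm{\Ad(\ell)w}\ge\norm\ell\,|B(w,v')|$ for all $w$. Hence, if $x_n\in\cK_j$, then $\norm{\Ad(\ell_n)w}\ge\varepsilon\norm{\ell_n}$ on a set of $\eta_{x_n}$-measure at least $\frac12$.

Suppose that also $\norm{\Ad(\ell_n^{-1})v}<c\norm{\ell_n}$. For $w$ in that set,
\[
|B(\Ad(\ell_n)w,v)|=|B(w,\Ad(\ell_n^{-1})v)|\le\frac c\varepsilon\norm{\Ad(\ell_n)w}.
\]
Thus $(\Ad(\ell_n)\eta_{x_n})(D(v,c/\varepsilon))\ge\frac12$. By \eqref{eq:harm} the left side is a non-negative martingale, and its initial value is at most $\omega(c/\varepsilon)$. It reaches $\frac12$ with probability at most $2\omega(c/\varepsilon)$, which is below $1/j$ for small $c$.
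\end{proof}

Extend the walk to $X\times\PP(\fs)$ by $(x,w)\mapsto(xs,\Ad(s^{-1})w)$. By \eqref{eq:harm} and the $\iota$-invariance of $m$, the measure $d\eta_x(w)\,d\mu(x)$ is stationary. Let $(\Xi,\bP)$ be the two-sided stationary process. Its coordinates are
\[
\ell_n,\qquad x_n=x_0\ell_n,\qquad w_n=\Ad(\ell_n^{-1})w_0\qquad(n\in\mathbb Z),
\]
with $\ell_0=1$. Let $\bP_x$ be its law given $x_0=x$.

By reversibility, under $\bP_x$ the backward path $(\ell_{-n})_{n\ge0}$ has the law of the walk from $x$. Given $x_0$ and $(\ell_n)_{n\ge-k}$, the line $w_{-k}$ has law $\eta_{x_{-k}}$. Consequently, for $x$ outside a null set,
\begin{equation}\label{eq:onlyz}
\text{the $\bP_x$-law of $(\ell_n,w_n)_{n\in\mathbb Z}$ depends only on $z(x)$.}
\end{equation}

Define the \emph{level} at time $n$ by $t_n=\log\norm{\Ad(\ell_n^{-1})w_0}$, with $w_0$ a unit vector. Its increments are stationary, and are bounded by a constant $R$.

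\begin{lem}\label{lem:pos}
Almost surely $t_n\to\pm\infty$ as $n\to\pm\infty$.
\end{lem}
\begin{proof}
By Birkhoff's theorem $t_n/n$ has the same limit in both directions. By Lemma \ref{lem:good} and Poincar\'e recurrence to the sets $\cK_j$, this limit is the top exponent $\lim\frac1n\log\norm{\ell_n}$. Being an invariant function of a stationary Markov chain, the exponent depends only on $x_0$. If it vanished on a set of positive measure, Fact \ref{f:proj}(3) would give an equivariant map from that set to $\Prob(\PP(\fs))$. By Fact \ref{f:proj}(1) this would be a projective factor.
\end{proof}

\subsection{Stopping at a prescribed size}

\begin{prop}\label{prop:stop}
There exist an integer $j$, constants $C,T_0$, a set $X_*\subset X$ of positive measure, and probability measures $\vartheta_{z,T}$ on $S$ with the following property. For all $x\in X_*$, $T\ge T_0$ and $0\ne v\in\fs$, the set of $\ell\in S$ satisfying
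\begin{equation}\label{eq:stop}
x\ell\in\cK_j\qquad\text{and}\qquad C^{-1}e^T\norm v\le\norm{\Ad(\ell^{-1})v}\le Ce^T\norm v
\end{equation}
has $\vartheta_{z(x),T}$-measure greater than $\frac12$.
\end{prop}
\begin{proof}
\emph{Step 1: parametrizing by level.}
Regard $(\xi,t)\in\Xi\times\R$ as the trajectory $\xi$ with levels $t+t_n$. Re-indexing time gives an action of $\mathbb Z$ which preserves $\bP\times dt$. Let $N(u)$ be the first time at which the level is at least $u$. It exists by Lemma \ref{lem:pos}.

The set $\{N(0)=0\}$ is a fundamental domain for this action, and it lies in $\Xi\times[0,R]$. So the quotient carries a finite measure $\Lambda$, which is preserved by the flow $\phi_u$ that subtracts $u$ from all levels. The image of $\Lambda$ under $x_{N(0)}$ is at most $R\mu$.

On the quotient, let $\cF_u$ be the $\sigma$-algebra generated by the trajectory and its levels up to time $N(u)$. These increase with $u$. The fundamental domain is defined by conditions on times $n\le0$. Hence, given $\cF_0$, the trajectory after time $N(0)$ is the Markov chain started at $(x_{N(0)},w_{N(0)})$. By invariance under the flow, the same holds at every level $u$.

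Let $\mathcal B_j$ be the event that $x_{N(0)}\notin\cK_j$, or that the path from time $N(0)$ onwards is not $j$-good for $w_{N(0)}$. Put
\[
M_j=\sup_{u<0}\Lambda\bigl(x_{N(0)}\notin\cK_j\bigm|\cF_u\bigr),\qquad F_j=\mathbf 1_{\mathcal B_j}+M_j.
\]
We compute these conditional probabilities by running the chain from time $N(u)$, so they are step functions of $u$. Lemma \ref{lem:good} and Doob's inequality give
\[
\Lambda(\mathcal B_j)\le R\bigl(\mu(X\setminus\cK_j)+1/j\bigr),\qquad \int M_j^2\,d\Lambda\le4R\,\mu(X\setminus\cK_j).
\]
Thus $\int F_j\,d\Lambda\to0$.

By Birkhoff's theorem the averages $\frac1T\int_{-T}^0F_j\circ\phi_u\,du$ converge almost everywhere to a function $\bar F_j\le2$, and $\int\bar F_j\,d\Lambda\to0$. Neither the convergence at $(\xi,t)$ nor the limit depends on $t$. Moreover a flow-invariant set is $\Lambda$-null exactly when the corresponding subset of $\Xi$ is $\bP$-null. We conclude that the averages converge at $(\xi,0)$ for $\bP$-almost every $\xi$, and that
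\begin{equation}\label{eq:Fbar}
\int\bar F_j\,d\bP\longrightarrow0\qquad(j\to\infty).
\end{equation}

\emph{Step 2: the random element.}
Draw $\xi$ from $\bP_x$ and give it the levels $t_n$. Independently draw $b$ uniformly from $[-T/2,0]$, and put
\[
u=\frac{b-T}2,\qquad k=N(u)\le0 .
\]
Then $u$ is uniform in $[-3T/4,-T/2]$, and $u<b$. Restart the chain at $(x_k,w_k)$, at level $t_k$, with fresh randomness. Stop it when its level first reaches or exceeds $b$. Let $\ell'$ be the product of the new steps, and set $\ell=\ell_k\ell'$. By \eqref{eq:onlyz} the law of $\ell$ depends only on $z(x)$ and $T$. This law is $\vartheta_{z(x),T}$.

\emph{Step 3: the estimate.}
Let $x\in\cK_j$ and $v\ne0$, and put $v_k=\Ad(\ell_k^{-1})v$. Suppose that:
\begin{enumerate}
\item[(a)] $\phi_u(\xi,0)\notin\mathcal B_j$;
\item[(b)] the backward path from $x$ is $j$-good for $v$;
\item[(c)] the new path is $j$-good for both $v_k$ and $w_k$;
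\item[(d)] $x\ell\in\cK_j$.
\end{enumerate}
We write $\asymp$ for equality up to factors depending only on $c_j$ and $R$.

By (a), $x_k\in\cK_j$ and the old path from $x_k$ is $j$-good for $w_k$. That path reaches $x\in\cK_j$ at time $0$, having expanded $w_k$ by $e^{-t_k}$. Hence $\norm{\ell_k}=\norm{\ell_k^{-1}}\asymp e^{-u}$. Now (b) gives $\norm{v_k}\asymp e^{-u}\norm v$.

By (c) and (d), applied first to $w_k$ and then to $v_k$, we get $\norm{\ell'}\asymp e^{b-u}$ and
\[
\norm{\Ad(\ell^{-1})v}\asymp\norm{\ell'}\norm{v_k}\asymp e^{b-2u}\norm v=e^T\norm v.
\]
So (a)--(d) imply \eqref{eq:stop}.

By Lemma \ref{lem:good}, the probability that (a) holds while (b) or (c) fails is at most $3/j$. Given $\xi$ and $b$, the probability that (d) fails is at most $M_j(\phi_b(\xi,0))$, by the definition of $M_j$. The total probability of failure is therefore at most
\[
\frac3j+4\int\frac1T\int_{-T}^0F_j(\phi_r(\xi,0))\,dr\,d\bP_x(\xi).
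\]
This bound does not involve $v$. For almost every $x$ it tends to $3/j+4\int\bar F_j\,d\bP_x$ as $T\to\infty$. By \eqref{eq:Fbar} we may choose $j$, and then $T_0$, so that it is less than $\frac12$ for all $T\ge T_0$ and all $x$ in a set $X_*\subset\cK_j$ of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Poincar\'e recurrence there are $x\in X_*$ and $m_i\to\infty$ such that the points $y_i=xa^{m_i}$ lie in $X_*$ and converge to $x$. Write $y_i=xg_i\exp(v_i)$, with $g_i\to1$ in $G'$ and $v_i\to0$ in $\fs$. If $v_i=0$, then a fixed conjugate of $a^{m_i}g_i^{-1}$ lies in the finite group $\Gamma\cap G'$. So $v_i\ne0$ for large $i$.

Put $\delta=1/(Cj)$ and $T_i=\log(\delta/\norm{v_i})$, so that $T_i\to\infty$. Since $z(y_i)=z(x)$, Proposition \ref{prop:stop} applies to $x$ and to $y_i$ with the same measure on $S$. Two sets of measure greater than $\frac12$ must meet. Hence there is $s_i\in S$ with
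\[
xs_i,\ y_is_i\in\cK_j,\qquad \delta/C\le\norm{\Ad(s_i^{-1})v_i}\le1/j .
\]
As $s_i$ commutes with $g_i$, we have $y_is_i=xs_i\,g_i\exp(\Ad(s_i^{-1})v_i)$. We also have $z(y_is_i)=z(xs_i)$.

Passing to a subsequence, we obtain points $x'$ and $x'\exp(v)$ of $\cK_j$ with $0<\norm v\le1/j$. Continuity of $z$ on $\cK_j$ gives $z(x')=z(x'\exp v)=z(x')\exp v$. This contradicts the choice of $\cK_j$.
\end{proof}

\section{Degenerate limits}\label{sec:limits}

In this section we deduce Theorems \ref{thm:main} and \ref{thm:problem}. Throughout, $\lambda\in i\fa^*$.

\subsection{Parabolic subgroups}

\begin{prop}\label{prop:par}
In the situation of Fact \ref{f:imp}, let $H=Q_Z$. Then the mass of any $\lambda$-spherical vector $\psi\in\cH$ is absolutely continuous with respect to $dx$.
\end{prop}
\begin{proof}
The vector $\psi$ is a smooth right $K$-invariant function $f\colon S\to\cH_0$, and $f_0=f(1)$ is a smooth vector for $\tau$. Since $S=Q_ZK$,
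\begin{equation}\label{eq:Kavg}
\sigma_\psi(F)=\int_K\sigma_{f_0}(kF)\,dk.
\end{equation}

Let $\{N_i\}$ be an orthonormal basis of $\fu_Z$ with $[Z,N_i]=\alpha_iN_i$, so that $\alpha_i>0$. The Casimir elements of $\fs$ and $\fl_Z$ are related by
\[
\Omega_\fs=\Omega_{\fl}-2Z_\rho-2\sum_iN_i\,\theta N_i,
\]
where $Z_\rho$, in the center of $\fl_Z$, is dual to the differential of $\delta_H^{1/2}$. On $K$-invariant vectors we may replace $-\theta N_i$ by $N_i$. When we evaluate at $1$, the twist by $\delta_H^{1/2}$ cancels the term $-2Z_\rho$, up to a constant. Thus $f_0$ is an eigenvector of the symmetric operator
\[
D=\tau(\Omega_\fl)+2\sum_i\tau(N_i)^2 .
\]
As $Z$ commutes with $\Omega_\fl$, the virial identity reads
\[
0=\bigl\langle[\tau(Z),D]f_0,f_0\bigr\rangle=-4\sum_i\alpha_i\norm{\tau(N_i)f_0}^2 .
\]
Hence $f_0$ is fixed by $U_Z$, and $f$ is left $U_Z$-invariant.

It follows that every element of $\fu_ZU(\fs_{\mathbb C})\psi$ vanishes at $1$. Fact \ref{f:sph}(1), applied to $-Z$, then shows that a non-zero polynomial in $\tau(Z)$ annihilates $f_0$. So $f_0$ is a finite sum of $U_Z$-invariant eigenvectors of the unitary group $\tau(\exp\R Z)$. By Fact \ref{f:lattice}(3), the mass of each summand is a multiple of $dx$. Therefore $\sigma_{f_0}$ is absolutely continuous, and by \eqref{eq:Kavg} so is $\sigma_\psi$.
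\end{proof}

\subsection{Reductive subgroups}\label{sub:red}

Let $H<S$ be a proper $\theta$-stable algebraic subgroup, and let $o$ be the base point of $S/K$. Write $\fp=\fp_H\oplus\fq$ orthogonally, where $\fp_H=\fp\cap\operatorname{Lie}(H)$. Then $\fq\ne0$, because $\fp$ generates $\fs$. The orbit $Ho=\exp(\fp_H)o$ is totally geodesic. The nearest-point projection $\operatorname{pr}\colon S/K\to Ho$ is $H$-equivariant and $1$-Lipschitz.

When $H$ is large, all geodesics normal to $Ho$ may be singular. The next lemma shows that their endpoints nevertheless fill an open subset of some flag variety.

\begin{lem}\label{lem:normal}
There are $0\ne Z_0\in\overline{\fa^+}$ and a non-empty bounded open set $\cO\subset S$ such that $\operatorname{pr}(g\exp(tZ_0)o)$ stays bounded for $g\in\cO$ and $t\ge0$.
\end{lem}
\begin{proof}
For $Z\in\fp$ let $c(Z)\in\overline{\fa^+}$ be its $K$-conjugate. Choose $Z\in\fq$ whose centralizer has the least possible dimension. Then $c$ maps a neighbourhood of $Z$ in $\fq$ into a single open face of the chamber, and is smooth there. Moving $Z$ slightly, we may assume that $c|_\fq$ has constant rank near $Z$.

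Let $\fz$ be the centralizer of $Z$ in $\fp$. Its orthogonal complement in $\fp$ is $\fz^\perp=[\fk,Z]$. Near $Z$, the set $\mathcal N=\{Z'\in\fq:c(Z')=c(Z)\}$ is a manifold whose tangent space at $Z$ is $\fq\cap\fz^\perp$.

Let $\zeta$ be the point at infinity of the ray $\exp(tZ)o$. Define
\[
\Phi\colon\fp_H\times\mathcal N\to S\zeta
\]
by sending $(P,Z')$ to the point at infinity of $\exp(P)\exp(tZ')o$. This ray is normal to $Ho$, and projects to the single point $\exp(P)o$.

Identify the tangent space of $S\zeta$ at $\zeta$ with $\fz^\perp$, by means of the infinitesimal action. Let $J$ be the square root of $(\ad Z)^2$ on $\fz^\perp$, which is positive definite. Suppose $[Z,N]=\alpha N$ with $\alpha>0$. Since $N$ fixes $\zeta$, the elements $N-\theta N\in\fp$ and $-N-\theta N\in\fk$ move $\zeta$ in the same way. The second moves $Z$ in the direction $\alpha(N-\theta N)$. It follows that
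\[
d\Phi_{(0,Z)}(P,Z'')=P^\perp+J^{-1}Z'',
\]
where $P^\perp$ is the component of $P$ in $\fz^\perp$.

This map is onto. Indeed, let $v\in\fz^\perp$ be orthogonal to its image. Then $v\perp\fp_H$, so $v\in\fq\cap\fz^\perp$. Taking $Z''=v$ gives $\langle v,J^{-1}v\rangle=0$, and so $v=0$.

Thus every point of a neighbourhood of $\zeta$ in $S\zeta$ is the endpoint of a normal ray starting near $o$. Put $Z_0=c(Z)$. Take $\cO$ so that the rays $g\exp(tZ_0)o$ with $g\in\cO$ end in this neighbourhood. The distance between two asymptotic rays does not increase, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:red}
A representation of $S$ unitarily induced from $H$ contains no non-zero $\lambda$-spherical vector.
\end{prop}
\begin{proof}
Let $\psi$ be such a vector. It is a smooth function $f\colon S\to\cH_0$ with $\int_{H\bs S}\norm f^2<\infty$. Write $a_t=\exp(tZ_0)$.

\emph{Step 1: decay along $Z_0$.}
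We claim that for each $b\in S$,
\begin{equation}\label{eq:L2ray}
\int_0^\infty e^{2t\rho(Z_0)}\int_{\cO}\norm{f(ga_tb)}^2\,dg\,dt<\infty .
\end{equation}
Since $\psi=\kappa\psi$ for a suitable $\kappa\in C_c(K\bs S/K)$, there is a compact set $C\subset S$ such that $\norm{f(sb)}^2\ll\int_{sC}\norm f^2$ for all $s$. Put $\mathcal R=\bigcup_{t\ge0}\cO a_tC$. By Lemma \ref{lem:normal} the set $\operatorname{pr}(\mathcal Ro)$ is bounded. Hence $\{h\in H:h\mathcal R\cap\mathcal R\ne\emptyset\}$ is bounded, and so $\int_{\mathcal R}\norm f^2<\infty$.

Fix $s\in\mathcal R$, and consider the pairs $(g,t)$ with $g\in\cO$ and $s\in ga_tC$. The parameter $t$ is confined to an interval of bounded length. For each $t$, the element $g$ lies in a translate of $\cO^{-1}\cO\cap a_tCC^{-1}a_t^{-1}$, which has volume $O(e^{-2t\rho(Z_0)})$. Fubini's theorem now bounds the integral in \eqref{eq:L2ray} by a multiple of $\int_{\mathcal R}\norm f^2$.

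\emph{Step 2: decay in regular directions.}
For $\chi\in C_c^\infty(\cO)$ and $e\in\cH_0$ put
\[
F(s)=\int\chi(g)\langle f(gs),e\rangle\,dg .
\]
The functional $f'\mapsto\int\chi\langle f',e\rangle$ is represented by a smooth vector of the induced representation. Projecting that vector to the subrepresentation generated by $\psi$, we find $F(s)=\langle s\psi,v\rangle$ with $v\in\pi_\lambda$ smooth. In particular $F$ is a bounded joint eigenfunction on $S/K$.

Choose an open neighbourhood $\Omega$ of $1$ in $K$ with $(\operatorname{supp}\chi)\Omega\subset\cO$. For $k\in\Omega$ and $T\in\overline{\fa^+}$ set
\[
y(t)=e^{\rho(T+tZ_0)}F\bigl(k\exp(T+tZ_0)\bigr).
\]
By \eqref{eq:L2ray} with $b=\exp T$, we have $y\in L^2(0,\infty)$.

Let $\gamma(T)$ be the minimum of $\alpha(T)$ over the roots $\alpha$ with $\alpha(Z_0)>0$. By Fact \ref{f:sph}(1), the vector $q_{Z_0}(Z_0+\rho(Z_0))\psi$ is a finite sum of terms $N\psi'$. Here $\psi'$ is smooth, and $N$ lies in the root space of $-\alpha$ for one of these roots. For $T'\in\fa$,
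\[
\langle\exp(T')N\psi',k^{-1}v\rangle=-e^{-\alpha(T')}\langle\exp(T')\psi',Nk^{-1}v\rangle .
\]
Fact \ref{f:sph}(2) therefore gives, uniformly in $k$, $T$ and $t\ge0$,
\[
r(t):=q_{Z_0}\Bigl(\frac d{dt}\Bigr)y(t)\ll(1+\norm T+t)^d\,e^{-\gamma(T)-t\gamma(Z_0)} .
\]

The roots of $q_{Z_0}$ are purely imaginary, so the fundamental solution of $q_{Z_0}(d/dt)$ grows at most polynomially. Integrating $r$ against it from $+\infty$, we obtain an exponentially decaying solution $y_1$ of $q_{Z_0}(d/dt)y_1=r$, with $y_1(0)\ll(1+\norm T)^de^{-\gamma(T)}$. The difference $y-y_1$ is an exponential polynomial with imaginary exponents. It lies in $L^2(0,\infty)$, so it vanishes. We have shown that
\[
F(k\exp T)\ll(1+\norm T)^d\,e^{-\rho(T)-\gamma(T)}\qquad(k\in\Omega,\ T\in\overline{\fa^+}).
\]

On an open cone $\mathcal C$ whose closure meets the walls only at $0$ we have $\gamma(T)\gg\norm T$. So $F$ is square integrable on $\Omega\exp(\mathcal C)K$, and $F=0$ by Fact \ref{f:sph}(3). Since $\chi$ and $e$ were arbitrary, $f=0$.
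\end{proof}

\subsection{Example: real hyperbolic space}\label{sub:example}

Let $S=\mathrm{SO}_0(d,1)$ and $H=\mathrm{SO}_0(d-1,1)$, and let $r$ be the signed distance to the hyperplane $Ho$. On $H$-invariant functions the Laplacian is $\partial_r^2+(d-1)\tanh(r)\,\partial_r$, and the invariant measure is $(\cosh r)^{d-1}dr$. The function $f=(\cosh r)^{2-d}$ satisfies $\Delta f=-(d-2)f$, and it is square integrable when $d\ge4$. In that range its eigenvalue $d-2$ lies below the tempered threshold $(d-1)^2/4$. So Proposition \ref{prop:red} is false for non-tempered parameters.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:problem}]
Let $u$ be the class of $(u_n)$ in an ultrapower of $L^2(X)$, taken along a non-principal ultrafilter. Both $S$ and $C_0(X)$ act on this space. Taking $\kappa$ with $\hat\kappa(\lambda)=1$ shows that $s\mapsto su$ is continuous, and the hypothesis then says that $u$ is $\lambda$-spherical. The closed span $\cH$ of the vectors $F\cdot su$, for $F\in C_0(X)$ and $s\in S$, is a covariant representation of $S$. The projection of $u$ to $\cH$ is $\lambda$-spherical and has mass $\sigma$.

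Split $\cH$ into the subspaces of vectors whose mass is absolutely continuous, respectively singular, with respect to $dx$. Both subspaces are $S$-invariant. Let $\psi$ be the component of $u$ in the singular subspace. It is $\lambda$-spherical, and $\sigma_\psi$ is the singular part of $\sigma$. Both parts of $\sigma$ are $a$-invariant. The absolutely continuous part is thus a multiple of $dx$, by Fact \ref{f:lattice}(2). It remains to show that $\psi=0$.

Suppose not, and normalize $\psi$. Let $\mu=\int\sigma_\psi s\,d\kappa_0(s)$, where $\kappa_0$ is a probability measure equivalent to Haar measure on $S$. Then $\mu$ is $a$-invariant and $S$-quasi-invariant, and it agrees with $\sigma_\psi$ on $S$-invariant sets. Moreover $\sigma_\psi$ is absolutely continuous with respect to $\mu$. Indeed, if $\mu(A)=0$ then $E(A)s\psi=0$ for almost all $s$, and by continuity also for $s=1$.

Suppose that $\beta\colon X'\to\Prob(\PP(V))$ is a projective factor of $\mu$. By Fact \ref{f:proj}(1), the space of $S$-orbits in $\Prob(\PP(V))$ is a standard Borel space. Decompose $E(X')\cH$ as a direct integral over it. Almost every fibre is a covariant representation carried by the preimage of a single orbit $H\bs S$, with $H$ proper and algebraic. The component of $E(X')\psi$ in almost every fibre is $\lambda$-spherical.

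Now apply Facts \ref{f:proj}(2) and \ref{f:imp} to each fibre. If $H$ is reductive, the component vanishes by Proposition \ref{prop:red}. Otherwise $H\bs S$ maps equivariantly onto some $Q_Z\bs S$, and the component has absolutely continuous mass by Proposition \ref{prop:par}. So the restriction of $\sigma_\psi$ to $X'$ is absolutely continuous. It is also singular, so $\mu(X')=\sigma_\psi(X')=0$, contrary to the definition of a projective factor.

Thus $\mu$ has no projective factor, and $\mu=dx$ by Theorem \ref{thm:rigid}. The non-zero singular measure $\sigma_\psi$ is then absolutely continuous, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to a subsequence along which $\bar\mu_n\to\bar\mu_\infty$, $\nu_n^S\to\lambda\in i\fa^*$ and $\nu_n/\norm{\nu_n}\to\tilde\nu_\infty$. The $S$-component of $\tilde\nu_\infty$ is zero.

We apply the degenerate lift \cite[Thm.\ 1 and \S4]{Sil}; see \cite[\S5.1]{SV} for semisimple groups. After passing to a further subsequence, it gives a bounded sequence of vectors $\tilde\psi_n$, in the irreducible representations generated by the $\psi_n$, such that $|\tilde\psi_n|^2dx$ converges to a measure $\sigma$ projecting to $\bar\mu_\infty$. The measure $\sigma$ is invariant under a non-trivial connected diagonalizable group $A_1$, namely the part of the Iwasawa torus fixed by the stabilizer of $\tilde\nu_\infty$ in the Weyl group of $G$. That stabilizer contains the Weyl group of $S$, so $A_1\subset G'$.

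The vector $\tilde\psi_n$ is the image of a function on $K_G$, in the compact picture of the principal series, which is left invariant under the centralizer of $\tilde\nu_\infty$. This centralizer contains the direct factor $K$ of $K_G$. Hence $\tilde\psi_n$ is $K$-invariant, and so it is $\nu_n^S$-spherical for $S$.

Theorem \ref{thm:problem} now applies with $u_n=\tilde\psi_n$ and any $a\ne1$ in $A_1$. It shows that $\sigma$ is a multiple of $dx$, so $\bar\mu_\infty$ is a multiple of $dy$. When $Y$ is compact, $\bar\mu_\infty$ is a probability measure, and so it equals $dy$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} N. Anantharaman and L. Silberman, \emph{A Haar component for quantum limits on locally symmetric spaces}, Israel J. Math. 195 (2013).
\bibitem{BS} E. van den Ban and H. Schlichtkrull, \emph{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces}, J. reine angew. Math. 380 (1987).
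\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem{BL} S. Brooks and E. Lindenstrauss, \emph{Joint quasimodes, positive entropy, and quantum unique ergodicity}, Invent. Math. 198 (2014).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. reine angew. Math. 387 (1988).
\bibitem{dFS} A. de Faveri and Z. Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.
\bibitem{EL08} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008).
\bibitem{EsL} A. Eskin and E. Lindenstrauss, \emph{Random walks on locally homogeneous spaces}, preprint.
\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
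\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).
\bibitem{Gui} Y. Guivarc'h, \emph{Exposants de Liapunoff des marches al\'eatoires \`a pas markovien}, Publ. S\'em. Math. Inform. Rennes (1980), fasc. 1.
\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. (2) 171 (1996).
\bibitem{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in: Lyapunov Exponents, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{Lin01} E. Lindenstrauss, \emph{On quantum unique ergodicity for $\Gamma\bs\mathbb H\times\mathbb H$}, Int. Math. Res. Not. (2001).
\bibitem{Lin06} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).
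\bibitem{SS1} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.
\bibitem{SS2} Z. Shem-Tov and L. Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.
\bibitem{Sil} L. Silberman, \emph{Quantum unique ergodicity on locally symmetric spaces: the degenerate lift}, Canad. Math. Bull. 58 (2015).
\bibitem{SV} L. Silberman and A. Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007).
\bibitem{Tak} M. Takesaki, \emph{Covariant representations of $C^*$-algebras and their locally compact automorphism groups}, Acta Math. 119 (1967).
\bibitem{WW} T. Weich and L. L. Wolf, \emph{Absence of principal eigenvalues for higher rank locally symmetric spaces}, arXiv:2205.03167.
\bibitem{Zim} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
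\end{thebibliography}

\end{document}
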